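# Uniformly Valid Inference on Variance Components in Linear Models with Many Fixed Effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linear models with many fixed effects are a standard tool for dividing the variation of an outcome among workers, firms, schools or regions. Their variance components are quadratic forms in the coefficients and can be estimated without bias under arbitrary heteroskedasticity. Confidence intervals are harder to obtain, because the estimator need not be asymptotically normal and its limit involves parameters that cannot be estimated. The available intervals require all but a fixed number of eigenvalues of the quadratic form to be negligible. We remove this requirement. A closed-form interval, derived from empirical likelihood, is shown to be asymptotically valid uniformly over all spectra, with length of the order of the true standard deviation. It uses the normal quantile $z$ and extends each endpoint by $z^2+1$ times an extreme eigenvalue, and this constant is sharp. Under a leave-three-out condition, a second version is also valid for all spectra and attains the oracle length in the normal regime. That condition cannot be weakened to leave-two-out. The main tool is a sharp, dimension-free bound on the gap between the mean and the median of a Gaussian quadratic form.

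## 1 Introduction

Matched data, such as the employer–employee records studied by Abowd et al. (1999), are usually analyzed with a separate fixed effect for each unit. The quantities of interest are variances and covariances of these effects. The number of effects is often proportional to the sample size, the errors are heteroskedastic, and the network linking the units may be poorly connected. The last feature can make estimated variance components far from normal, even in very large samples.

Kline et al. (2020) gave an unbiased leave-out estimator and the first general inference theory for it. They assume that at most a fixed number $q$ of eigenvalues of the quadratic form are non-negligible. For $q\ge1$ they use the curvature bound of Andrews and Mikusheva (2016), whose critical value diverges with $q$ at any given positive curvature. Anatolyev and Sølvsten (2023) test any number of linear restrictions, but their null hypothesis removes the unknown noncentralities that an interval must handle. Kolesár et al. (2026) treat clustered errors in the normal regime. Bei and Navjeevan (2026) study degenerate functions of a parameter of fixed dimension. Related uniformity questions for row and column random effects are considered by Davezies et al. (2025), Hounyo and Lin (2026) and LeMinh (2026). To our knowledge, it has remained open whether a variance component admits a valid interval of the right length with no condition on the spectrum.

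We settle this question in the model

$$y_i=x_i^T\beta+\epsilon_i,\qquad i=1,\dots,n,\qquad \theta=\beta^TA\beta. \tag{1}$$

The design $X=(x_1,\dots,x_n)^T$ is nonrandom with full column rank, and $A$ is a known symmetric matrix. The errors are independent with mean zero and unknown variances $\sigma_i^2$. The number of regressors may be proportional to $n$.

Our approach resembles the one that Zhang et al. (2022) developed for mixed-effects models with independent clusters. They take a quadratic statistic orthogonal to the nuisance covariance matrices, normalize it by empirical likelihood, rescale the normalizer, and correct the calibration at the boundary. In model (1) there are $n$ nuisance variance components, and orthogonality means that the quadratic form has zero diagonal. The difficulty is the last step. The boundary is replaced by a quadric of growing dimension and arbitrary curvature. We show that its effect on coverage is controlled by the two extreme eigenvalues alone.

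The following notation is used. Put $\mu=X\beta$, $\Sigma=\mathrm{diag}(\sigma_i^2)$ and $M=I-X(X^TX)^{-1}X^T$. The Euclidean and operator norms are written $\|\cdot\|$, the Frobenius norm $\|\cdot\|_F$, and the $L^t$ norm of a random variable $\|\cdot\|_t$. For symmetric $H$, let $\lambda_+(H)=\max\{\lambda_{\max}(H),0\}$ and $\lambda_-(H)=\lambda_+(-H)$. The standard normal distribution function is $\Phi$. The letter $K$ denotes constants that do not depend on $n$.

## 2 Leave-out estimator of the variance component $\theta$

Let $C$ be any nonrandom symmetric matrix with $X^TCX=A$ and $C_{ii}=0$ for all $i$. Then $\hat\theta=y^TCy$ is unbiased for $\theta$, whatever the $\sigma_i^2$. The estimator of Kline et al. (2020) corresponds to

$$C=B-\tfrac12(DM+MD),\quad B=X(X^TX)^{-1}A(X^TX)^{-1}X^T,\quad D=\mathrm{diag}(B_{ii}/M_{ii}).$$

Define

$$g=Cy,\qquad H=\Sigma^{1/2}C\Sigma^{1/2},\qquad \Gamma=4\sum_i g_i^2\sigma_i^2,\qquad T=\|H\|_F^2 .$$

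The variance of $\hat\theta$ is

$$s^2=4\sum_i(C\mu)_i^2\sigma_i^2+2T=E\Gamma-2T,$$

and we assume $s>0$. The influence of observation $i$ is measured by $\rho_i^2=(C\mu)_i^2+\sum_jC_{ij}^2$.

We impose the following conditions, for fixed $\kappa,\gamma>0$.

**Condition 1.** For all $i$, $\sigma_i^2\ge\kappa$ and $E|\epsilon_i|^{4+\gamma}\le1/\kappa$.

**Condition 2.** For all $i$, $M_{ii}\ge\kappa$.

**Condition 3.** As $n\to\infty$, $\delta=\max_i\rho_i/s\to0$.

Condition 2 keeps the leverages away from one. Condition 3 is a Lindeberg condition, which says that no single observation carries a fixed share of the variance. None of the three requires any eigenvalue of $C$ to be negligible.

Everything in (1) may depend on $n$, and our theorems hold along every sequence satisfying their conditions. They are therefore uniform over designs, matrices $A$, coefficients and error laws, for given $\kappa$, $\gamma$ and given rates in the conditions.

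## 3 Likelihood ratio interval under Gaussian errors

We first treat Gaussian errors with known variances, where the result holds in finite samples.

**Theorem 1.** Let $\xi\sim N(0,I_d)$ and $F(\xi)=2b^T\xi+\xi^TH\xi-\mathrm{tr}(H)$, and write $\lambda_+=\lambda_+(H)$. For every $d$, every vector $b$, every symmetric $H$ and every $z\ge0$:

1. $P\{F(\xi)\ge-\lambda_+\}\ge1/2$;
2. $P\{\max_{\|u\|\le z}F(\xi+u)<-\lambda_+\}\le1-\Phi(z)$;
3. $P\{F(\xi)+z\|\nabla F(\xi)\|+(z^2+1)\lambda_+<0\}\le1-\Phi(z)$.

Applying the theorem to $-F$ gives the bounds on the other side. In particular, $F$ has a median in $[-\lambda_+(H),\lambda_-(H)]$. For convex $F$, the upper bound is a special case of Kwapień (1994). Sen (1989) studied the median of the noncentral chi-square law. We have not found part 1 for general quadratic forms in the literature.

To interpret part 2, let $Y\sim N(m,I_d)$. The likelihood ratio interval for $m^THm$ with the $\chi_1^2$ critical value $z^2$ is $\{(Y+u)^TH(Y+u):\|u\|\le z\}$. Shift it by $-\mathrm{tr}(H)$, and extend it by $\lambda_-(H)$ below and $\lambda_+(H)$ above. The result has coverage at least $2\Phi(z)-1$, in any dimension and at any curvature.

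## 4 Empirical likelihood interval for the variance component $\theta$

Fix $\alpha\in(0,1)$ and $z=\Phi^{-1}(1-\alpha/2)$. Let $r_i=(My)_i/M_{ii}$ be the leave-one-out residual, and define

$$\hat s^2=4\sum_i g_i^2r_i^2,\qquad \hat H=\mathrm{diag}(r)\,C\,\mathrm{diag}(r),\qquad \hat\lambda_\pm=\lambda_\pm(\hat H).$$

Give the $i$th residual the weight $1+u_i$, so that $y_i$ becomes $y_i+u_ir_i$. The Euclidean form of empirical likelihood (Owen, 1991) admits the weights with $\|u\|\le z$. The reweighted estimator is $\hat\theta+2\sum_ig_ir_iu_i+u^T\hat Hu$. It lies between $\hat\theta-z\hat s-z^2\hat\lambda_-$ and $\hat\theta+z\hat s+z^2\hat\lambda_+$. Adding the median correction of Theorem 1 gives the interval $\mathcal I(\hat s)$, where

$$\mathcal I(\tilde s)=\big[\hat\theta-z\tilde s-(z^2+1)\hat\lambda_-,\ \ \hat\theta+z\tilde s+(z^2+1)\hat\lambda_+\big]. \tag{2}$$

We call an interval $[L_n,U_n]$ *valid* if $\limsup P(\theta<L_n)\le\alpha/2$ and $\limsup P(\theta>U_n)\le\alpha/2$.

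**Theorem 2.** Under Conditions 1–3, the interval $\mathcal I(\hat s)$ is valid, and its expected length is at most $Ks$.

This interval has no tuning parameter, and it needs no bound on $\mu$. Section 6.1 shows that $z^2+1$ cannot be replaced by a smaller constant.

## 5 Intervals of oracle length

The normalizer $\hat s^2$ is too large for two reasons. The leave-one-out residuals overstate the errors. In addition, $\Gamma$ counts the quadratic part of the variance twice, as jackknife estimators do (Efron and Stein, 1981). Both effects can be removed under a further condition.

**Condition 4.** For every set $S$ of at most three indices, $\lambda_{\min}(M_{SS})\ge\kappa$. Moreover, $\max_i|\mu_i|\le1/\kappa$.

Let $G^S=(M_{SS})^{-1}$. For $i\in S$, the residual of observation $i$ from the fit that omits $S$ is

$$r_i^S=\sum_{a\in S}G^S_{ia}(My)_a.$$

We write $ijk$ for the set $\{i,j,k\}$, allowing repeated indices. For $i\ne j$, define $w^i_{jk}=G^{ij}_{jj}M_{jk}+G^{ij}_{ji}M_{ik}$, so that $r_j^{ij}=\sum_kw^i_{jk}y_k$. The leave-three-out construction of Anatolyev and Sølvsten (2023) gives

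$$\hat\Gamma=4\sum_{i,j,k}C_{ij}C_{ik}\,y_iy_jy_k\,r_i^{ijk},\qquad \hat T=\sum_{i\ne j}\sum_kC_{ij}^2w^i_{jk}\,y_iy_jy_k\,r_i^{ijk}.$$

Let $c_l$, $h_l$ and $\hat h_l$ be the eigenvalues of $C$, $H$ and $\hat H$, ordered by decreasing absolute value and padded with zeros. For a nonrandom integer $q=q_n\ge0$, put

$$\hat s_q^2=\max\Big\{\hat\Gamma-2\hat T+2\sum_{l\le q}\hat h_l^2,\ 0\Big\}.$$

**Theorem 3.** Suppose that Conditions 1, 3 and 4 hold.

1. If $c_{q+1}=o(s)$, then $\mathcal I(\hat s_q)$ is valid and has length $O_p(s)$. This requirement holds for every design whenever $q\to\infty$, at any rate.
2. If $\sum_{l\le\max(q,1)}c_l^2=o(s^2)$, then the endpoints of $\mathcal I(\hat s_q)$ are $\hat\theta\pm zs+o_p(s)$, and its coverage tends to $1-\alpha$.
3. The ratio $(\hat\theta-\theta)/s$ converges to $N(0,1)$ if and only if $c_1=o(s)$.

The critical value does not depend on $q$, which is why $q$ may diverge. The choice of $q$ can be based on the design alone. If $c_1/\|C\|_F\to0$, then $q=0$ satisfies parts 1 and 2. If $\|C\|_F=O(|c_1|)$, then any $q\to\infty$ satisfies part 1, and it satisfies part 2 whenever $\hat\theta$ is asymptotically normal.

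The number three in Condition 4 cannot be lowered.

**Proposition 1.** There is a family of models satisfying Conditions 1–3, and Condition 4 for sets of at most two indices, in which $c_1=o(s)$ but no statistic $\tilde s$ satisfies $\tilde s/s\to1$ in probability along every sequence. Hence no interval has the oracle length throughout this family.

## 6 Examples

### 6.1 A single mean

Let the $y_i$ be independent $N(a/\sqrt n,1)$, with $x_i=1$ and $A=n$. Then $\theta=a^2$ and $C=(\mathbf 1\mathbf 1^T-I)/(n-1)$. With $Y\sim N(a,1)$,

$$(\hat\theta,\hat s,\hat\lambda_+)\to(Y^2-1,\,2|Y|,\,1)$$

in distribution. Replace $z^2+1$ in (2) by $z^2+1-\eta$, with $\eta>0$. The upper endpoint then falls below $\theta$ with limiting probability

$$P\{|Y|<\sqrt{a^2+\eta}-z\}.$$

As $a\to\infty$, this equals $\alpha/2+\eta\Phi'(z)/(2a)+o(1/a)$, which exceeds $\alpha/2$. So the constant in Theorem 2 is sharp. With no correction at all, $a=0$ and $z=1.96$, the probability is $0.19$ instead of $0.025$.

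### 6.2 A chain of firms

Consider $N$ firms with effects $\psi_1,\dots,\psi_N$, and four workers moving between each consecutive pair. Their wage changes have means $\beta_j=\psi_{j+1}-\psi_j$. The variance of the firm effects is $\beta^TA\beta$, with $A_{jl}=j(N-l)/N^2$ for $j\le l$.

The nonzero eigenvalues of $B$ are $\{16N\sin^2(\pi l/2N)\}^{-1}$, which are of order $N/l^2$. No fixed number of them dominates the rest, so the spectral condition of Kline et al. (2020) fails for every $q$.

On the other hand, $M_{SS}\succeq I/4$ for $|S|\le3$, the entries of $C$ are bounded, and $\|C\|_F$ is of order $N$. For bounded $\|\beta\|$ we get $\delta=O(N^{-1/2})$. Under Condition 1, Theorem 2 applies, and so does Theorem 3(1) with $q\to\infty$.

## 7 Discussion

We have shown that intervals for variance components in model (1) need no spectral condition. Leave-one-out estimability suffices for validity and for length of the order of $s$. Leave-three-out estimability also gives the oracle length in the normal regime.

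The results have limits. The errors are assumed independent. Condition 3 excludes networks in which a bounded number of observations determines a fixed share of the variance. Outside the normal regime the intervals can be conservative, and we do not claim that they are the shortest possible. Any diverging $q$ is safe for coverage, but the oracle length is proved only when the first $q$ eigenvalues are jointly negligible. We have not studied finite-sample performance by simulation.

## Appendix A. Proofs and complements

### A.1 Proof of Theorem 1

The Gaussian isoperimetric inequality (Borell, 1975; Sudakov and Tsirelson, 1978) states the following. If a closed set has standard Gaussian measure at least $1/2$, then the points within distance $z$ of it have measure at least $\Phi(z)$. Applied to $\{F\ge-\lambda_+\}$, it shows that part 1 implies part 2. Part 3 follows because $F(\xi+u)\le F(\xi)+z\|\nabla F(\xi)\|+z^2\lambda_+$ for $\|u\|\le z$.

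We prove part 1 by moving the inversion integral to a path of steepest descent, a device familiar from saddlepoint approximation (Lugannani and Rice, 1980).

*Step 1: the characteristic function.* If $\lambda_+=0$, apply the result to $F+\eta(\xi_0^2-1)$, with a new coordinate $\xi_0$, and let $\eta\downarrow0$. So assume $\lambda_+>0$. After rotating and rescaling, $H$ is diagonal with largest entry $1/2$. For $Z\sim N(0,1)$, scalars $b,h$ and purely imaginary $t$,

$$\log Ee^{t\{2bZ+h(Z^2-1)\}}=\frac{2b^2t^2}{1-2ht}+\frac12\int_0^{2h}\frac{t^2v}{1-vt}\,dv. \tag{A1}$$

For $h=1/2$, the last term equals $-\frac12\log(1-t)-t/2$.

Let $W=F+\frac12+\sqrt{2\eta}\,Z+\eta Z'$, where $Z$ is standard normal, $Z'$ is standard Cauchy, and $F,Z,Z'$ are independent. For $t=\mathrm iu$ with $u>0$, (A1) gives

$$Ee^{tW}=(1-t)^{-1/2}e^{\Lambda(t)},\qquad \Lambda(t)=\int\frac{t^2}{1-vt}\,\nu(dv)+\mathrm i\eta t .$$

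Here $\nu$ is a finite positive measure with compact support in $(-\infty,1]$, and $\nu(\{0\})\ge\eta$. The function $\Lambda$ is analytic in the upper half-plane. It suffices to prove $P(W>0)\ge1/2$ for every $\eta>0$, since letting $\eta\downarrow0$ then gives $P(F+1/2\ge0)\ge1/2$.

*Step 2: inversion.* For $\mathrm{Im}\,t>0$, put $w=\sqrt{1-t}$ and $J(t)=\log\{(1-w)/(1+w)\}$, using principal branches. We have

$$\frac{1-w}{1+w}=\frac{1-|w|^2-2\mathrm i\,\mathrm{Im}\,w}{|1+w|^2},\qquad \mathrm{Im}\,w<0 .$$

Hence $J$ is analytic, $0<\mathrm{Im}\,J<\pi$, and

$$\mathrm{Im}\,J(t)\ge\pi/2\quad\text{whenever }|1-t|\ge1. \tag{A2}$$

Also $J'(t)=1/(t\sqrt{1-t})$, and $\mathrm{Im}\,J(t)=\arg t+o(1)$ as $t\to0$. The inversion formula of Gil-Pelaez (1951) gives

$$P(W>0)-\frac12=\frac1\pi\int_0^\infty\mathrm{Im}\,Ee^{\mathrm iuW}\,\frac{du}{u}=\frac1\pi\int_0^{\mathrm i\infty}\mathrm{Im}\{e^{\Lambda(t)}J'(t)\,dt\}. \tag{A3}$$

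*Step 3: the path.* Write $t=Re^{\mathrm i\varphi}$ with $0<\varphi<\pi$. Then

$$\frac{\mathrm{Im}\,\Lambda(t)}{R^2\sin\varphi}=\int\frac{2\cos\varphi-vR}{1-2vR\cos\varphi+v^2R^2}\,\nu(dv)+\frac\eta R\cot\varphi. \tag{A4}$$

The derivative of the integrand with respect to $\cos\varphi$ is $2/|1-vt|^4>0$. So (A4) has a negative derivative in $\varphi$ and decreases from $+\infty$ to $-\infty$. It has a unique zero $\varphi(R)$, which is smooth in $R$. The function $\Lambda$ is real on the path $t(R)=Re^{\mathrm i\varphi(R)}$. This path has three properties.

(a) *It lies in $\{|1-t|\ge1\}$.* If $|1-t|<1$, then $2\cos\varphi>R$. Since $v\le1$ on the support of $\nu$, both terms in (A4) are then positive.

(b) *$\varphi(R)\to\pi/2$ as $R\to0$ and as $R\to\infty$.* Fix $\varphi\ne\pi/2$. For small $R$, the last term of (A4) dominates and has the sign of $\cos\varphi$. As $R\to\infty$, dominated convergence gives $\Lambda(t)/t^2\to\nu(\{0\})>0$, uniformly on closed subsectors of the upper half-plane. So (A4) again has the sign of $\cos\varphi$.

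(c) *$\Lambda$ decreases along the path.* On the path, $\mathrm{Re}\{t\Lambda'(t)\}=\partial_\varphi\mathrm{Im}\,\Lambda<0$. The derivative $\dot\Lambda=d\Lambda(t(R))/dR$ is real and equals $t\Lambda'(t)\{R^{-1}+\mathrm i\varphi'(R)\}$. Dividing by $t\Lambda'$ and taking real parts gives $R^{-1}=\dot\Lambda\,\mathrm{Re}(t\Lambda')/|t\Lambda'|^2$. Hence $\dot\Lambda<0$.

*Step 4: conclusion.* By Cauchy's theorem, we may replace the imaginary axis in (A3) by the path. The small connecting arc contributes $O(|\varphi(R)-\pi/2|)\to0$. The large one contributes $o(1)$, because $\mathrm{Re}\,\Lambda\le-cR^2$ on it for some $c>0$. Integrating by parts,

$$\pi\Big\{P(W>0)-\frac12\Big\}=\int_0^\infty e^{\Lambda(t(R))}\,d\,\mathrm{Im}\,J(t(R))=\int_0^\infty\Big\{\mathrm{Im}\,J(t(R))-\frac\pi2\Big\}\big(-de^{\Lambda(t(R))}\big).$$

The boundary terms vanish because $\mathrm{Im}\,J\to\pi/2$ at zero and $e^\Lambda\to0$ at infinity. The last integral is nonnegative by (A2), (a) and (c). ∎

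### A.2 Proof of Theorem 2

In Sections A.2 and A.3 we rescale $C$ so that $s=1$. Then

$$\sum_i\rho_i^2\le K,\qquad \sum_i\rho_i^4\le K\delta^2\to0 .$$

We use two standard bounds, valid for nonrandom $a$ and $W$:

$$\|a^T\epsilon\|_{4+\gamma}\le K\|a\|,\qquad \mathrm{var}(a^T\epsilon+\epsilon^TW\epsilon)\le K(\|a\|^2+\|W\|_F^2). \tag{A5}$$

The first is the Marcinkiewicz–Zygmund inequality. It gives $\|g_i\|_4\le K\rho_i$ and $\|r_i\|_{4+\gamma}\le K$.

Put $\xi=\Sigma^{-1/2}\epsilon$ and $b=\Sigma^{1/2}C\mu$. Then

$$F:=\hat\theta-\theta=2b^T\xi+\xi^TH\xi,\qquad \Gamma=4\|b+H\xi\|^2 .$$

Let $b_{(l)}\ge0$ be the coordinates of $b$ in an eigenbasis of $H$, so that $\sum_l(4b_{(l)}^2+2h_l^2)=1$. Every subsequence has a further subsequence along which $h_l\to h_l^*$ and $b_{(l)}\to b_l^*$ for all $l$, and $\lambda_+(H)\to\lambda^*$. Put $\omega^2=1-\sum_l(4b_l^{*2}+2h_l^{*2})\ge0$. With independent standard normal $Z_l$, define

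$$F^*=\omega Z_0+\sum_{l\ge1}\{2b_l^*Z_l+h_l^*(Z_l^2-1)\},\qquad \Gamma^*=\omega^2+4\sum_{l\ge1}(b_l^*+h_l^*Z_l)^2 .$$

**Lemma A1.** Along such a subsequence, $(F,\ \Gamma-2T+2\sum_lh_l^{*2})\to(F^*,\Gamma^*)$ in distribution.

*Proof.* We first reduce to Gaussian $\xi$, by the replacement argument of Rotar' (1979) and Mossel et al. (2010). The term $4\sum_i(H^2)_{ii}(\xi_i^2-1)$ in $\Gamma$ has variance at most $K\sum_i\rho_i^4\to0$, and can be dropped. Any fixed linear combination of $F$ and the rest of $\Gamma$ is multilinear in $\xi$.

In such a combination, the coefficient of $\xi_i$ is an affine function of the other coordinates. Its $L^4$ norm is at most $K\rho_i$, because $\|b\|$ and $\|H\|$ are bounded and the $i$th row of $H$ has norm at most $K\rho_i$. By a third-order Taylor expansion, replacing $\xi_i$ with a standard normal variable changes the characteristic function at a fixed argument by at most $K\rho_i^3$. The total change is at most $K\delta\to0$.

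Now let $\xi$ be Gaussian and work in the eigenbasis. Fix $L$. The contributions of the first $L$ coordinates converge. The remaining contributions are independent of them. Put $\omega_L^2=\sum_{l>L}(4b_{(l)}^2+2h_l^2)$.

- By (A1), the remaining part of $F$ has characteristic function $\exp\{-u^2\omega_L^2/2+O(|u|^3|h_{L+1}|)\}$.
- The remaining part of $\Gamma-2T$ has mean $\omega_L^2$ and variance at most $Kh_{L+1}^2$.

Since $h_{L+1}^2\le1/(2L)$ for all $n$, the claim follows by letting $n\to\infty$ and then $L\to\infty$. ∎

**Lemma A2.** Suppose $\tilde s\ge0$ satisfies $\tilde s^2\ge\Gamma-2\sum_{l>L}h_l^2-o_p(1)$ for every fixed $L$, and $\hat\lambda_\pm\ge\lambda_\pm(H)-o_p(1)$. Then $\mathcal I(\tilde s)$ is valid.

*Proof.* By the symmetry $C\mapsto-C$, it suffices to treat the upper endpoint. We may work along a subsequence as above. The hypothesis gives $\tilde s^2\ge\Gamma-2T+2\sum_lh_l^{*2}-o_p(1)$. By Lemma A1 and the portmanteau theorem,

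$$\limsup P\{F+z\tilde s+(z^2+1)\hat\lambda_+<0\}\le P\{F^*+z\sqrt{\Gamma^*}+(z^2+1)\lambda^*\le0\}.$$

Take $0<z'<z$. Since $\Gamma^*>0$ almost surely, the right side is at most

$$P\{F^*+z'\sqrt{\Gamma^*}+(z'^2+1)\lambda^*<0\}.$$

Truncate the series defining $F^*$ and $\Gamma^*$ after $L$ terms. The truncated $\Gamma^*$ is the squared gradient norm of the truncated $F^*$, whose eigenvalues are at most $\lambda^*$. Theorem 1(3) bounds the corresponding probability by $1-\Phi(z')$. The event is open, so this bound passes to the limit $L\to\infty$. Finally let $z'\uparrow z$. ∎

**Lemma A3.** We have $\hat\lambda_\pm\ge\lambda_\pm(H)-o_p(1)$. For every fixed $L$, we also have $\sum_{l\le L}\hat h_l^2\ge\sum_{l\le L}h_l^2-o_p(1)$.

*Proof.* Fix $l$. Suppose that, along a subsequence, the $l$th largest eigenvalue of $H$ tends to some $\lambda>0$. We show that the $l$th largest eigenvalue of $\hat H$ is at least $\lambda-o_p(1)$. This statement and its analogue for $-H$ imply the lemma.

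Let $\bar\sigma_i^2=Er_i^2\ge\sigma_i^2$. Since $\sum_ia_ir_i^2=\epsilon^TM\,\mathrm{diag}(a_i/M_{ii}^2)M\epsilon$, (A5) gives

$$\mathrm{var}\Big(\sum_ia_ir_i^2\Big)\le K\|a\|^2 .$$

Let $v$ be a unit vector in the span of the eigenvectors of the $l$ largest eigenvalues. The eigenvalue equation gives $\max_i|v_i|=O(\delta)$. Define $w_i=r_i\sigma_iv_i/\bar\sigma_i^2$ and $u_i=r_iw_i$. Then $w^T\hat Hw=u^TCu$, $Eu=\Sigma^{1/2}v$ and $\|u\|=O_p(1)$. The variance bound gives

$$\|w\|^2=\sum_iv_i^2\sigma_i^2/\bar\sigma_i^2+o_p(1)\le1+o_p(1),\qquad E\|C(u-Eu)\|^2\le K\sum_{i,j}C_{ji}^2v_i^2\le K\delta^2 .$$

Hence $w^T\hat Hw=v^THv+o_p(1)\ge\lambda-o_p(1)$. The errors are uniform in $v$, because $w$ is linear in $v$ and the span has fixed dimension. In particular, $v\mapsto w$ is injective with probability tending to one. The Courant–Fischer theorem completes the proof. ∎

**Lemma A4.** Let $\eta_i$ be a centered function of $\epsilon_i$. Let $f_i$ be a sum of square-integrable functions, each involving at most three errors and none involving $\epsilon_i$. Then

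$$E\Big(\sum_i\eta_if_i\Big)^2\le4\sum_iE\eta_i^2\,Ef_i^2 .$$

*Proof.* The Hoeffding component of the sum indexed by a set $S$ is $\sum_{i\in S}\eta_i(f_i)_{S\setminus\{i\}}$. It vanishes unless $|S|\le4$. Apply the Cauchy–Schwarz inequality to each component, and use the orthogonality of the components. ∎

*Proof of Theorem 2.* Write $r_i=\epsilon_i+e_i$. Neither $e_i$ nor $g_i$ involves $\epsilon_i$, and $\|e_i\|_4\le K$. We have

$$\frac{\hat s^2-\Gamma}4\ge\sum_i(\epsilon_i^2-\sigma_i^2)g_i^2+2\sum_i\epsilon_ie_ig_i^2 .$$

By Lemma A4, the first sum has second moment at most $K\sum_i\rho_i^4\to0$.

For the second sum, fix $R\ge1$. Let $g_i'$ be $g_i$ with each $\epsilon_j$ replaced by the centered version of $\epsilon_j1\{|\epsilon_j|\le R\}$. Then

$$\|g_i-g_i'\|_2\le K\rho_i/R,\qquad \|g_i'\|_4\le K\rho_i,\qquad \|g_i'\|_8\le KR\rho_i .$$

By Hölder's inequality, replacing $g_i$ with $g_i'$ changes the sum by at most $K/R$ in $L^1$. By Lemma A4, the modified sum has second moment at most $KR^4\sum_i\rho_i^4\to0$. As $R$ is arbitrary, $\hat s^2\ge\Gamma-o_p(1)$. Lemmas A2 and A3 now give validity.

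The length bound follows from $E\hat s^2\le K\sum_i\rho_i^2\le K$ and $E\hat\lambda_\pm^2\le E\|\hat H\|_F^2\le K$. ∎

### A.3 Proof of Theorem 3

**Lemma A5.** Under Conditions 1, 3 and 4, $\hat\Gamma-\Gamma\to0$ and $\hat T-T\to0$ in $L^2$.

*Proof. Step 1: a common form.* Both $\hat\Gamma/4$ and $\hat T$ can be written as

$$Q=\sum_{i,j,k}\pi_{ijk}\,y_iy_jy_k\,r_i^{ijk},$$

where $\pi_{ijk}=0$ if $j=i$ or $k=i$. For $\hat T$ this uses $w^i_{ji}=0$.

Put $f_i=\sum_{j,k}\pi_{ijk}y_jy_k$. It equals $g_i^2$ in the first case and $\sum_jC_{ij}^2y_jr_j^{ij}$ in the second. In both cases $f_i$ does not involve $\epsilon_i$, and $\|f_i\|_2\le K\rho_i^2$. Define

$$\zeta_a=\sum_{(i,j,k):\,a\in\{i,j,k\}}\pi_{ijk}\,G^{ijk}_{ia}\,y_iy_jy_k,\qquad \Delta_l=(M\zeta)_l-y_lf_l .$$

Then $Q=\zeta^TM\epsilon$, so

$$Q-\sum_i\sigma_i^2f_i=\sum_i(y_i\epsilon_i-\sigma_i^2)f_i+\sum_l\epsilon_l\Delta_l .$$

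For $l\in S$ we have $\sum_{a\in S}G^S_{ia}M_{al}=1\{l=i\}$. Hence $\Delta_l$ contains only triples that avoid $l$, and it does not involve $\epsilon_l$. Lemma A4 and $\|M\|\le1$ give

$$E\Big(Q-\sum_i\sigma_i^2f_i\Big)^2\le K\sum_i\rho_i^4+K\sum_a\|\zeta_a\|_2^2. \tag{A6}$$

*Step 2: entries of $G^S$.* Put $m_{ij}=|M_{ij}|$. Then $\sum_jm_{ij}^2\le1$ and $\sum_j|C_{ij}|m_{ij}\le\rho_i$. All entries of $G^S$ are bounded. For $k\notin S$ and $v=G^SM_{Sk}$, block inversion gives

$$G^{S\cup\{k\}}_{SS}=G^S+G^{S\cup\{k\}}_{kk}vv^T,\qquad G^{S\cup\{k\}}_{Sk}=-G^{S\cup\{k\}}_{kk}v .$$

With $S=\{i\}$, this yields $G^{ij}_{ij}=O(m_{ij})$ and $G^{ij}_{ii}-G^i_{ii}=O(m_{ij}^2)$. With $S=\{i,j\}$, we then have $v_i=M_{ik}/M_{ii}+O(m_{ij}^2m_{ik}+m_{ij}m_{jk})$, and symmetrically for $v_j$. Therefore, for distinct $i,j,k$,

$$G^{ijk}_{ik}=O(m_{ik}+m_{jk}),\qquad G^{ijk}_{ia}-G^{ij}_{ia}=O(m_{ik}^2+m_{jk}^2)\quad(a=i,j), \tag{A7}$$

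$$G^{ijk}_{ij}-G^{ij}_{ij}=O\{m_{ik}m_{jk}+m_{ij}(m_{ik}^2+m_{jk}^2)\}, \tag{A8}$$

$$G^{ijk}_{ii}-G^{ij}_{ii}-G^{ik}_{ii}+G^i_{ii}=O\{m_{ij}m_{ik}+m_{jk}^2(m_{ij}^2+m_{ik}^2)\}. \tag{A9}$$

For (A9), the left side equals $G^{ijk}_{kk}v_i^2-G^{ik}_{kk}(M_{ik}/M_{ii})^2$, and $G^{ijk}_{kk}-G^{ik}_{kk}=O(m_{ij}^2+m_{jk}^2)$ by (A7). The bounds (A8) and (A9) also hold when $k=j$. Finally, $\|y_iy_jy_k\|_2\le K$ whenever $i\notin\{j,k\}$.

*Step 3: the case of $\hat\Gamma$.* By (A9), the terms of $\zeta_a$ with $i=a$ sum to

$$y_a\Big\{G^a_{aa}g_a^2+2g_a\sum_j(G^{aj}_{aa}-G^a_{aa})C_{aj}y_j+\sum_{j,k}R_{jk}C_{aj}C_{ak}y_jy_k\Big\},$$

where $\sum_{j,k}|R_{jk}C_{aj}C_{ak}|\le K\rho_a^2$. The expression in braces does not involve $\epsilon_a$. So these terms have $L^2$ norm at most $K\rho_a^2$.

The terms with $a\in\{j,k\}$ sum to

$$2\sum_iG^{ia}_{ia}C_{ia}y_iy_ag_i-\sum_iG^{ia}_{ia}C_{ia}^2y_iy_a^2+2\sum_{i,k}(G^{iak}_{ia}-G^{ia}_{ia})C_{ia}C_{ik}y_iy_ay_k .$$

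The first two sums have $L^2$ norm at most $K\delta\rho_a$. By (A8), the norm of the third is at most

$$K\sum_{i,k}|C_{ia}||C_{ik}|\{m_{ik}m_{ak}+m_{ia}(m_{ik}^2+m_{ak}^2)\}\le K\delta\rho_a .$$

Here we used $|C_{ik}|\le\delta$. We also used that the symmetric matrix $(|C_{ik}|m_{ik})$ has row sums, and hence norm, at most $\delta$. Thus $\sum_a\|\zeta_a\|_2^2\le K\delta^2$. Since $4\sum_i\sigma_i^2f_i=\Gamma$, (A6) proves the first claim.

*Step 4: the case of $\hat T$.* Fix $i\ne j$ and $a\in\{i,j\}$. By (A7), the contribution of this pair to $\zeta_a$ is

$$C_{ij}^2y_iy_j\Big\{G^{ij}_{ia}r_j^{ij}+\sum_{k\notin\{i,j\}}O(m_{ik}^2+m_{jk}^2)\,y_k\Big\},$$

which has $L^2$ norm at most $KC_{ij}^2$. If $a\notin\{i,j\}$, only $k=a$ contributes. Since $w^i_{ja}=O(m_{ia}+m_{ja})$, that contribution has norm at most $KC_{ij}^2(m_{ia}^2+m_{ja}^2)$. Hence

$$\|\zeta_a\|_2\le K\rho_a^2+K\sum_i\rho_i^2m_{ia}^2 .$$

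The Cauchy–Schwarz inequality gives $\sum_a\|\zeta_a\|_2^2\le K\sum_i\rho_i^4\to0$.

It remains to treat $\sum_i\sigma_i^2f_i=\sum_{i,j}\sigma_i^2C_{ij}^2y_jr_j^{ij}$, which has mean $T$. By the definition of $r_j^{ij}$, it equals $y^TWM\epsilon$ for a nonrandom matrix $W$. The $j$th row and $j$th column of $W$ have absolute sums at most $K\rho_j^2$. By (A5), the variance is at most $K(\|W^T\mu\|^2+\|W\|_F^2)\le K\sum_j\rho_j^4\to0$. ∎

*Proof of Theorem 3.* By Condition 1, $|c_l|/K\le|h_l|\le K|c_l|$.

*Part 1.* For fixed $L$, Lemmas A3 and A5 give

$$\hat s_q^2\ge\Gamma-2T+2\sum_{l\le\min(q,L)}h_l^2-o_p(1)\ge\Gamma-2\sum_{l>L}h_l^2-2Lh_{q+1}^2-o_p(1).$$

Since $h_{q+1}\to0$, Lemma A2 gives validity. The length is $O_p(1)$ because $\hat\Gamma$, $\hat T$ and $\|\hat H\|_F$ are. The last statement follows from $c_{q+1}^2\le\|C\|_F^2/(q+1)\le K/(q+1)$.

*Part 3.* If $c_1\to0$, every subsequential limit $F^*$ in Lemma A1 is standard normal. Conversely, suppose $F^*$ is normal. By Cramér's decomposition theorem, its independent summand $2b_1^*Z_1+h_1^*(Z_1^2-1)$ is normal or constant. This forces $h_1^*=0$.

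*Part 2.* Here $c_1\to0$. Lemmas A1 and A5 give $F\to N(0,1)$ and $\hat\Gamma-2\hat T\to1$ in probability.

Let $\hat H'$ be $\hat H$ with each $r_i$ replaced by $r_i1\{|r_i|\le R\}$. Its $l$th singular value is at most $R^2|c_l|$. Also $E\|\hat H-\hat H'\|_F^2\le KR^{-\gamma}$, because $\|r_i\|_{4+\gamma}\le K$. With $q'=\max(q,1)$,

$$E\sum_{l\le q'}\hat h_l^2\le2R^4\sum_{l\le q'}c_l^2+KR^{-\gamma}.$$

Letting $n\to\infty$ and then $R\to\infty$ shows that the left side tends to zero. Hence $\hat s_q\to1$ and $\hat\lambda_\pm\to0$ in probability. ∎

### A.4 Proof of Proposition 1

Take $N$ groups of three independent observations with values in $\{-1,1\}$. Group $j$ has mean $\beta_j$ with $\beta_j^2\le1/2$, and $\theta=\sum_j\beta_j^2$. The leave-out estimator is $\sum_jU_j$, where $U_j$ is the average of the three pairwise products in group $j$. Since $U_j^2=\frac13+\frac23U_j$,

$$s^2=\sum_j\Big(\tfrac13+\tfrac23\beta_j^2-\beta_j^4\Big)\ge N/3 .$$

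The quantities $\rho_i$ and $c_1$ are bounded, and $M_{SS}\succeq I/3$ for $|S|\le2$. So the stated conditions hold.

Draw the $\beta_j$ independently from one of two laws. The first is uniform on $\{\pm1/2\}$. The second puts mass $1/2$ at zero and mass $1/4$ at each of $\pm1/\sqrt2$. The two laws have the same first three moments, and the likelihood of a group is cubic in $\beta_j$. The data therefore have the same marginal distribution in both cases.

However, $s^2/N$ tends to $7/16$ under the first law and to $3/8$ under the second. A statistic with $\tilde s/s\to1$ along every sequence would converge uniformly in $\beta$. Then $\tilde s^2/N$ would have two different limits under the same distribution, which is impossible. ∎
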